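\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hk}{\mathcal H}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Finiteness of Hecke algebras of Fano varieties and log terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{Et}, Etingof attached a Hecke algebra to every smooth complex variety $X$ with an action of a finite group $G$. It is the quotient of the group algebra of the braid group of $X/G$ in which the loop around a reflection hypersurface of order $n$ satisfies a polynomial equation of degree $n$. The finite, affine and double affine Hecke algebras all arise in this way. Etingof proved that his algebra is flat over a formal neighborhood of the orbifold group algebra if $\pi_2(X)\otimes\mathbb Q=0$.

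That theorem says nothing about other values of the parameters. There the first question is whether the algebra is finite dimensional at all, and finiteness of the orbifold fundamental group gives no direct information. For complex reflection groups this was the main difficulty in the Brou\'e--Malle--Rouquier conjecture \cite{BMR}, and the published proofs overcome it one group at a time.

In this paper we show that finiteness of Hecke algebras is a general consequence of positive curvature. It needs neither a linear action nor any group action. We allow $X$ to carry, besides the action of $G$, a divisor $D=\sum(1-1/m_Y)Y$ with arbitrary Kawamata log terminal (klt) singularities, and we work over the ring $R=\Z[\mathbf q^{\pm1}]$ of all parameters. Our results are as follows.
\begin{enumerate}
\item If $X$ is projective and $-(K_X+D)$ is ample, or only nef and big, then the Hecke algebra is a finitely generated $R$-module. In particular, this holds for every Fano manifold with a finite group action.
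\item If $X$ is projective and $K_X+D$ is numerically trivial, then the Hecke algebra has polynomial growth, of degree at most $2\dim X$.
\item The local Hecke algebra of any klt point of $(X,D)$ is a finitely generated $R$-module.
\end{enumerate}
For example, let $f$ be a reduced polynomial whose log canonical threshold at the origin exceeds $1-1/m$. By (3), the group ring of the local fundamental group of $\{f\ne0\}$ becomes a finite module as soon as the meridians satisfy an equation of degree $m$. So the finiteness of Hecke algebras of complex reflection groups depends on only one property of the discriminant: it is log terminal.

When the parameters are those of the group algebra, (1) and (3) become the theorems of Kobayashi and Braun on finiteness of fundamental groups, in the case of a smooth ambient variety. In general they show that the irreducible local systems with the given degrees of local monodromy have bounded rank, and are rigid and integral.

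In Section 2 we prove a version of the theorems of Myers and Bishop for Hecke algebras. We remove the singularities of complex codimension at least $2$ and send them to infinity by a conformal change of the metric. On what remains, the Hecke algebra is spanned by geodesics without conjugate points, and these can be counted by volume comparison. In Section 3 we show that the required conformal change exists for the singular K\"ahler metrics attached to a klt pair. Section 4 contains the main theorems, their consequences and examples.

In Section 5 we discuss earlier work and what remains open. In particular, we do not treat singular ambient varieties other than quotients, and we do not determine the ranks of the algebras.

\section{Hecke algebras and geodesics}

\subsection{The Hecke algebra of a pair}\label{defs}

Let $X$ be a smooth connected complex algebraic variety and $G\subset\operatorname{Aut}(X)$ a finite group. Let
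$$D=\sum_Y(1-1/m_Y)Y$$
be a $G$-invariant divisor. Here $Y$ runs over the prime divisors of $X$, and the $m_Y$ are positive integers, almost all equal to $1$. The pair $(X,D)$ is {\it klt} at a point $x$ if $\prod_Y|f_Y|^{-2(1-1/m_Y)}$ is integrable near $x$, where $f_Y$ is a local equation of $Y$.

Let $G_Y$ be the pointwise stabilizer of $Y$, and put $n_Y=m_Y|G_Y|$. We call $Y$ a {\it mirror} if $n_Y>1$. Let $X'$ be the set of points which have trivial stabilizer and lie on no mirror. The {\it braid group} is $B=\pi_1(X'/G)$. Each mirror defines a conjugacy class of {\it meridians} $T_Y\in B$, represented by small loops around its image in $X/G$.

\begin{definition}
Let $R=\Z[q_{jY}^{\pm1}]$, where $Y$ runs over the mirrors modulo $G$ and $1\le j\le n_Y$. The {\it Hecke algebra} $\Hk(X,G,D)$ is the quotient of $R[B]$ by the relations
$$\prod_{j=1}^{n_Y}(T_Y-q_{jY})=0.$$
If $G$ fixes $x\in X$, the {\it local Hecke algebra} $\Hk_x(X,G,D)$ is defined in the same way, with $X$ replaced by a small $G$-invariant ball around $x$.
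\end{definition}

For $D=0$ this is the integral form of the algebra considered in \cite{Et}, Subsection 4.6.

\subsection{Cone orbifolds}\label{cone}

A {\it cone orbifold} is a connected smooth orbifold $O$, of real dimension $N$, whose singular points all have charts $\R^{N-2}\times\C$ with a group $\mu_n$ acting by rotations of $\C$. We denote its regular part by $O'$. The components of the singular locus are again called mirrors, and $n$ is the order of the mirror.

Let $R$ be any commutative ring. We say that a quotient $A$ of $R[\pi_1(O')]$ is {\it of Hecke type} if the meridians of each mirror of order $n$ satisfy in $A$ a monic equation of degree $n$ with invertible constant term. We use only one consequence of this: any $n$ consecutive powers of such a meridian span all its powers.

In the setting of Subsection \ref{defs}, let $Z\subset X$ consist of the singular points of the union of the mirrors and of the components of codimension $\ge2$ of the sets $X^g$, $g\in G$. Then $O=(X\setminus Z)/G$ is a cone orbifold, with order $n_Y$ along $Y$. We have $O'=X'/G$, and $\Hk(X,G,D)$ is of Hecke type.

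\subsection{The spanning theorem}

Let $O$ be a cone orbifold with a complete Riemannian metric, and let $A$ be of Hecke type. Let $x,y\in O'$. After fixing one path from $y$ to $x$, every path in $O'$ from $x$ to $y$ defines an element of $A$. Let $F_L(x,y)\subset A$ be the $R$-span of the paths of length $\le L$. Thus $F_\infty(x,y)=A$.

Call a geodesic starting at $x$ {\it admissible} if it lies in $O'$ and none of its interior points is conjugate to $x$. Let $\mathcal N_L(x,y)$ be the number of admissible geodesics from $x$ to $y$ of length $\le L$.

\begin{theorem}\label{span}
For almost every $x$, almost every $y$, and all $L\le\infty$, the module $F_L(x,y)$ is spanned by the admissible geodesics from $x$ to $y$ of length $\le L$.
\end{theorem}

\begin{proof}
The unit vectors based on the mirrors form a set of dimension $2N-3$. Its orbit under the geodesic flow has measure zero in the unit tangent bundle, which has dimension $2N-1$. So for almost every $x$, almost every geodesic issuing from $x$ misses the mirrors. Hence for almost every $y\ne x$, {\it all} orbifold geodesics from $x$ to $y$ miss the mirrors. Fix such $x$ and $y$.

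Let $S$ be the span of the admissible geodesics of length $\le L$, and suppose $S\ne F_L(x,y)$. Let $L_0\le L$ be the infimum of the lengths of the paths which are not in $S$. Choose paths $\gamma_k\notin S$ whose lengths tend to $L_0$, and parametrize them by $[0,L_0]$ with constant speed. We may assume that they converge uniformly to a $1$-Lipschitz path $\gamma$ in $O$. The following property is immediate from the definition of $L_0$.

\smallskip
$(*)$ If $t_1<t_2$ and $\ell<t_2-t_1$, then for large $k$ the path $\gamma_k|_{[t_1,t_2]}$ is not an $R$-linear combination of paths of length $\le\ell$ with the same endpoints.
\smallskip

A short path near a regular point is homotopic in $O'$ to a minimal geodesic. So by $(*)$, $\gamma$ is a unit speed geodesic as long as it is in $O'$. Let $[0,T]$ be the largest interval on which $\gamma$ agrees with the orbifold geodesic having the same initial vector. We claim that $T=L_0$.

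If not, then $p=\gamma(T)$ lies on a mirror, say of order $n$. Use normal coordinates $\R^{N-2}\times\C$ at $p$. For small $\varepsilon$, the point $\gamma(T-\varepsilon)$ lifts to $a=-\varepsilon\xi$, where $\xi$ is a unit vector independent of $\varepsilon$. It is not tangent to the mirror, because mirrors are totally geodesic and $x\in O'$. Let $b$ be a lift of $\gamma(T+\varepsilon)$, so that $|b|\le\varepsilon$. Let $a_k\to a$ and $b_k\to b$ be lifts of $\gamma_k(T\mp\varepsilon)$.

In the regular part of this chart modulo $\mu_n$, the homotopy class of a path from $a_k$ to $b_k$ is determined by its total angle around the mirror. These angles form a progression with step $2\pi/n$, and one step is multiplication by a meridian. So all such paths are linear combinations of the $n$ paths whose angles lie in $(-\pi,\pi]$. The latter are the straight segments $[a_k,\zeta b_k]$, $\zeta\in\mu_n$, where a segment which meets the mirror should be slightly perturbed. On the ball of radius $2\varepsilon$ the metric is Euclidean up to a factor $1+O(\varepsilon^2)$. Therefore $(*)$ gives
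$$\max_\zeta|a-\zeta b|\ge2\varepsilon\,(1-O(\varepsilon^2)).$$
By the parallelogram law, $\zeta b=\varepsilon\xi+O(\varepsilon^2)$ for some $\zeta$.

Thus $\gamma(T+\varepsilon)\in O'$ for all small $\varepsilon>0$. So just after $T$ the path $\gamma$ is a geodesic issuing from $p$, and its direction is $\xi$ modulo $\mu_n$. This contradicts the maximality of $T$, and the claim is proved.

So $\gamma$ is an orbifold geodesic from $x$ to $y$, and it lies in $O'$ by the choice of $y$. All paths close to $\gamma$ are then homotopic to it in $O'$. Hence $\gamma\notin S$, and no nearby path is shorter than $\gamma$. The second property implies that $\gamma$ has no interior conjugate points. Thus $\gamma$ is admissible, so $\gamma\in S$, a contradiction.
\end{proof}

\subsection{Counting geodesics}

Now let $g$ be a metric on $O$, not necessarily complete, and let $u\ge1$ be a smooth function such that $u^2g$ is complete. We define $F_L$ and $\mathcal N_L$ using $u^2g$, whereas $\Ric$, $\vol$ and the Laplacian $\Delta$ refer to $g$. Put $\sigma=(N-3)/(N-1)$. Let $V_\kappa(L)$ be the volume of a ball of radius $L\le\infty$ in the simply connected $N$-dimensional space of constant curvature $\kappa$.

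The next proposition is a form of the weighted volume comparison of \cite{WY,AX}.

\begin{proposition}\label{count}
Assume that $N\ge3$ or $u=1$. Suppose that on the $u^2g$-ball of radius $L$ around $x\in O'$ we have
\begin{equation}\label{curv}
u^{2\sigma}\Big(\Ric(\xi,\xi)-\frac{\Delta u}{u}\Big)\ge(N-1)\kappa
\end{equation}
for all $g$-unit vectors $\xi$. Then
$$\int_{O'}\mathcal N_L(x,y)\,d\!\vol(y)\le u(x)^{N-2}V_\kappa(L).$$
\end{proposition}

\begin{proof}
Consider an admissible geodesic. Let $t$ be its $g$-arclength, let a prime denote $d/dt$, and let $\nu$ be its $g$-unit tangent vector. It is normal to the immersed $u^2g$-spheres $\Sigma$ around $x$. Let $J$ be their $g$-area element per unit solid angle, $\mathrm{II}$ their second fundamental form, and $H=J'/J$ their mean curvature. Put $\phi=\log u$.

The spheres move with normal speed $f=1/u$. Hence $\nabla_\nu\nu$ is the component of $\nabla\phi$ tangent to $\Sigma$, and
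$$H'=-\frac{\Delta_\Sigma f}{f}-|\mathrm{II}|^2-\Ric(\nu,\nu).$$
We have $\Delta_\Sigma f=\Delta f-\nabla^2f(\nu,\nu)-Hf'$, where
$$\frac{\Delta f}{f}=-\frac{\Delta u}{u}+2|\nabla\phi|^2,\qquad
\frac{\nabla^2f(\nu,\nu)}{f}=\frac{f''-\langle\nabla f,\nabla_\nu\nu\rangle}{f}=-\phi''+|\nabla\phi|^2 .$$
Put $h=H+\phi'$ and $Q=\Ric(\nu,\nu)-\Delta u/u$. These formulas give
\begin{align*}
h'&=-Q-|\nabla\phi|^2-H\phi'-|\mathrm{II}|^2\\
&\le-Q-h\phi'-\frac{(h-\phi')^2}{N-1}\le-Q-\sigma h\phi'-\frac{h^2}{N-1}.
\end{align*}
Introduce the parameter $s$ by $ds=u^{-\sigma}dt$, and let $\lambda=u^\sigma h=\frac d{ds}\log(uJ)$. By \eqref{curv},
$$\frac{d\lambda}{ds}\le-\frac{\lambda^2}{N-1}-(N-1)\kappa .$$
Also, $uJ\sim u(x)^{N-2}s^{N-1}$ as $s\to0$. Let $\operatorname{sn}_\kappa$ be the solution of $y''+\kappa y=0$ with $y(0)=0$, $y'(0)=1$. By Riccati comparison,
$$uJ\le u(x)^{N-2}\operatorname{sn}_\kappa(s)^{N-1},$$
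and $s\le\pi/\sqrt\kappa$ if $\kappa>0$.

Since $u\ge1$, we have $s\le L$ and $J\,dt=u^{\sigma}J\,ds\le uJ\,ds$. By the area formula, the integral in the proposition is the integral of $J\,dt$ over all initial directions and all $t$ for which the geodesic is admissible and of length $\le L$. This implies the statement.
\end{proof}

\subsection{A Myers theorem}

The functions $u$ will be built from Green functions with poles at the removed points. We use the following observation.

\begin{lemma}\label{cover}
Let $N\ge4$, and let $Z$ be a compact subset of a metric space $(E,d)$ whose $(N-3)$-dimensional Hausdorff measure is zero. Suppose that for each $z\in Z$ we have a function $\Gr_z\ge0$ on $E\setminus Z$, with $\Gr_z\ge c\,d(z,\cdot)^{2-N}$ on $B(z,r_0)$. Here $c,r_0>0$ do not depend on $z$.

Then there are $z_k\in Z$ and $b_k>0$, with $\sum b_k<\infty$, such that $v=\sum b_k\Gr_{z_k}$ has infinite integral along every rectifiable path in $E\setminus Z$ converging to a point of $Z$.
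\end{lemma}

\begin{proof}
For each $j\ge1$, cover $Z$ by finitely many balls centered in $Z$, with radii $r<r_0/2$ satisfying $\sum r^{N-3}\le2^{-j}$. Let $B(z_k,r_k)$ be all these balls, and put $b_k=r_k^{N-3}$. Then $v\ge 2^{2-N}c/r_k$ on $B(z_k,2r_k)$.

Every point of $Z$ lies in balls $B(z_k,r_k)$ of arbitrarily small radius. So every terminal part of a path converging to this point crosses one of the annuli $r_k\le d(z_k,\cdot)\le2r_k$. The integral of $v$ over every terminal part is therefore at least $2^{2-N}c$.
\end{proof}

\begin{theorem}\label{myers}
Let $M$ be a closed connected Riemannian manifold of dimension $N\ge2$ with $\Ric\ge N-1$. Let $G$ be a finite group of isometries, such that the fixed sets of all its subgroups have even codimension. Let $Z$ be the union of the components of these sets which have codimension $\ge4$. Then any algebra of Hecke type for $O=(M\setminus Z)/G$ is generated as an $R$-module by at most
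$$|G|\vol(S^N)/\vol(M)$$
elements.
\end{theorem}

\begin{proof}
If $Z$ is empty, put $v=0$. Otherwise, apply Lemma \ref{cover} to the Green functions of $M$, shifted so as to be positive, and average over $G$. We get a smooth function $v\ge0$ on $O$ with $\Delta v\le C$, such that $u^2g$ is complete for $u=1+\varepsilon v$ and every $\varepsilon>0$. Then \eqref{curv} holds with $\kappa=1-O(\varepsilon)$.

Let $m\le\infty$ be the minimal number of generators. By Theorem \ref{span} and Proposition \ref{count}, for almost every $x$ we have
$$m\vol(M)/|G|\le u(x)^{N-2}V_\kappa(\infty).$$
Choose $x$ for which this holds for all small $\varepsilon=1/j$, and let $j\to\infty$.
\end{proof}

\section{The K\"ahler metrics of a klt pair}

\subsection{Analytic preliminaries}

We write $dd^c=\sqrt{-1}\,\partial\bar\partial$. The letters $c,C$ denote positive constants which may change from line to line. Let $(X,\omega_0)$ be a compact K\"ahler manifold of dimension $n$, and put $N=2n$. We will use the following known results.

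\smallskip
(K) (Ko\l odziej \cite{K1,K2}). Let $p>1$, and let $\mu\ge0$ be an $L^p$ function with $\int\mu\,\omega_0^n=\int\omega_0^n$. Then the equation $(\omega_0+dd^c\varphi)^n=\mu\,\omega_0^n$ has a unique continuous $\omega_0$-plurisubharmonic solution with $\sup\varphi=0$. Its $C^\alpha$ norm is bounded in terms of $\|\mu\|_{L^p}$, for some $\alpha=\alpha(n,p)\in(0,1)$. If $\mu_j\to\mu$ in $L^1$ with bounded $L^p$ norms, then $\varphi_j\to\varphi$ uniformly.

\smallskip
(Y) (Yau's theorem for orbifolds; see \cite{J}, Section 6.5). On a compact K\"ahler orbifold, every K\"ahler class contains a metric with any prescribed smooth positive volume form of the correct total volume.

\smallskip
In the next two statements, $B(y_j,2r)$ are relatively compact balls of a fixed radius in K\"ahler manifolds of dimension $n\ge2$. We assume that on them $|\Ric|\le C$, and that $\vol B(y_j,r)\ge c$.

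\smallskip
(C) (Anderson \cite{An}, Cheeger--Colding--Tian \cite{CCT}). A subsequence of the balls $B(y_j,r)$ has a Gromov--Hausdorff limit. Outside a closed subset of Hausdorff dimension $\le N-4$, the limit is a complex manifold with a continuous K\"ahler metric. There the metrics and the complex structures converge in $C^{1,\beta}$, for every $\beta<1$.

\smallskip
(G) (see \cite{SY,SC}). Harmonic functions satisfy the Cheng--Yau interior gradient estimate, uniformly in $j$. For fixed $r'\le r$, the Dirichlet Green function of $B(y_j,r')$ with pole $y_j$ is at most $C\,d(y_j,\cdot)^{2-N}$, and it is at least $c\,d(y_j,\cdot)^{2-N}$ on $B(y_j,r'/2)$.

\smallskip
We denote by $U_\delta$ the ball of radius $\delta$ in a holomorphic coordinate chart. The following lemma is due to Y. Li \cite{Li}.

\begin{lemma}\label{holder}
Let $\omega=\omega_0+dd^c\varphi$ be a positive current on $U_1$ which is a smooth K\"ahler form outside a proper analytic subset $S$. Suppose that $\|\varphi\|_{C^\alpha}\le C$. Then the $\omega$-distance in $U_1\setminus S$ between points $y,y'\in U_{1/2}\setminus S$ is at most $C'|y-y'|^{\alpha/2}$, where $C'$ depends only on $C$, $\alpha$ and $\omega_0$.
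\end{lemma}

\begin{proof}
Let $\rho$ be the distance from $y$. Then $|d\rho|^2_{\omega_0}\le C\tr_{\omega_0}\omega$ outside $S$. Integrating by parts against a cutoff function, we see that the integral of $\omega\wedge\omega_0^{n-1}$ over a Euclidean ball of radius $\delta$ is $O(\delta^{N-2+\alpha})$. Since $S$ has real codimension $\ge2$, the function $\rho$ is locally in $W^{1,2}$ on $U_1$. Now apply Morrey's Dirichlet growth theorem.
\end{proof}

\subsection{The barrier function}

Let $X$ be projective of dimension $n\ge2$. Write $D=\sum_ic_iD_i$, where $c_i=1-1/m_i$, the $m_i\ge2$ are distinct, and the $D_i$ are reduced divisors without common components. Let $f_i$ be the canonical section of $\mathcal O(D_i)$. All line bundles will be given smooth Hermitian metrics.

Let $Z$ be a closed algebraic subset of codimension $\ge2$ which contains the singular points of $\bigcup D_i$. We regard $X\setminus Z$ as a cone orbifold with order $m_i$ along $D_i$, and smoothness on $X\setminus Z$ is understood in this sense.

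Fix a point $x$ at which $(X,D)$ is klt. Let $h$ be a section of a line bundle which vanishes at all non-klt points but not at $x$. If $(X,D)$ is klt everywhere, we take $h=1$. For a positive integer $l$ and a smooth function $F$ on $X$, consider the equation
\begin{equation}\label{MA}
\omega^n=e^F|h|^{2l}\prod_i|f_i|^{-2c_i}\,\omega_0^n,\qquad\omega=\omega_0+dd^c\varphi .
\end{equation}
We always assume that a constant has been added to $F$ so that the total volumes agree.

\begin{proposition}\label{barrier}
Let $l$ be large enough, and let $F$ be arbitrary. Then the density in \eqref{MA} lies in $L^p$ for some $p>1$, and the solution given by {\rm(K)} has the following properties.

(i) In a neighborhood $U$ of $x$ we have $\omega\ge c\,\omega_0$. On the orbifold $U\setminus Z$, the function $\varphi$ is smooth and $\omega$ is a K\"ahler metric.

(ii) There are a smaller neighborhood $U^0$ of $x$ and a smooth function $v\ge0$ on $U\setminus Z$, vanishing outside a compact subset of $U$, with the following properties. The function $\Delta v$ is bounded above, and it is zero on $U^0\setminus Z$. The integral of $v$ with respect to $\omega$-length is infinite along every path in $U\setminus Z$ of finite length converging to a point of $Z\cap U^0$.
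\end{proposition}

The proof is given in the next two subsections. The idea is to smooth the divisors, so that $\omega$ becomes a limit of orbifold metrics with bounded Ricci curvature. The divisors $D_i$ need not move on $X$. So we first add ample divisors which avoid $x$, and then compensate for them in the volume form.

\subsection{A lemma on smoothing}

Choose general sections $a_i$ of sufficiently ample line bundles, with $a_i(x)\ne0$, such that $s_i=f_ia_i$ is a section of a very ample bundle. Let $g_i$ be general sections of the same bundles as the $s_i$, and put $s_{i,t}=s_i+tg_i$. By Bertini's theorem, for small $t\ne0$ the divisors $\{s_{i,t}=0\}$ are smooth and have normal crossings. Likewise, the pair $(X,\sum c_i\operatorname{div}s_i)$ is klt wherever $h\ne0$.

\begin{lemma}\label{Lp}
There is $p>1$ such that, for large $l$, the functions $|h|^{2l}\prod_i|s_{i,t}|^{-2c_i}$ are bounded in $L^p(X)$ as $t\to0$.
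\end{lemma}

\begin{proof}
For $h=1$ this is a case of the semicontinuity theorem of \cite{DK}. In general, choose a rational $p>1$ such that $pc_i<1$ and $(X,p\sum c_i\operatorname{div}s_i)$ is still klt wherever $h\ne0$. Let $\mathcal D_i$, $X_0$ and $\mathcal E$ be the divisors of $s_{i,t}$, $t$ and $h$ on $X\times\C$. Take a log resolution of their union, and consider the log discrepancies of its divisors near $t=0$ with respect to
$$X_0+p\sum c_i\mathcal D_i-pl\,\mathcal E .$$

The strict transform of $X_0$ has log discrepancy $0$. For large $l$, all the others are positive. For divisors dominating $\C$, this holds because the fibers over small $t\ne0$ are klt. For divisors over $t=0$ whose center is not contained in $\mathcal E$, it holds by inversion of adjunction (\cite{KM}, Theorem 5.50). For the remaining divisors it holds because $l$ is large.

So the preimage of $X_0$ is covered by finitely many charts in which $t=z_0^{e_0}\cdots z_n^{e_n}$ with $e_0>0$, and in which the measure to be integrated over a fiber is at most
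$$C\prod_{k\ge0}|z_k|^{2b_k}\prod_{k\ge1}|dz_k/z_k|^2,\qquad b_0\ge0,\quad b_1,\dots,b_n>0 .$$
The fiber is at most $e_0$-to-one over the coordinates $z_1,\dots,z_n$. Hence the integrals are bounded.
\end{proof}

\subsection{Proof of Proposition \ref{barrier}}

{\it Step 1: approximation.} Choose nonzero $t_j\to0$, and put
$$\psi_j=\log(|h|^{2l}+\eta_j)+\sum_ic_i\log(|a_i|^2+\eta_j),\qquad
\mu_j=C_je^{F+\psi_j}\prod_i|s_{i,t_j}|^{-2c_i}.$$
Here $C_j$ normalizes the volume. By Lemma \ref{Lp}, if $\eta_j>0$ tends to zero fast enough, then the $\mu_j/C_j$ are bounded in $L^p$. They converge almost everywhere to the density in \eqref{MA}. So this density is in $L^p$, the convergence holds in $L^1$, and $C_j\to1$.

Let $X_j$ be the compact K\"ahler orbifold obtained from $X$ by assigning order $m_i$ to $\{s_{i,t_j}=0\}$. The form $\mu_j\omega_0^n$ is a smooth positive volume form on $X_j$. By (Y), it is the volume form of an orbifold metric $\omega_j=\omega_0+dd^c\varphi_j$, with $\sup\varphi_j=0$. By (K), the $\varphi_j$ are bounded in $C^\alpha(X)$ and converge uniformly to $\varphi$. Moreover,
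\begin{equation}\label{ricj}
\Ric\omega_j=\theta_0-dd^c\psi_j,
\end{equation}
where $\theta_0$ is a fixed smooth form on $X$. Note that $\psi_j\le C$ and $dd^c\psi_j\ge-C\omega_0$.

Let $\Box=\tr_{\omega_j}dd^c$ and $e=\tr_{\omega_j}\omega_0$. Apply the Chern--Lu inequality to the map $X_j\to X$. By \eqref{ricj} and the positivity of $C\omega_0+dd^c\psi_j$, we get $\Box\log e\ge-Ce-\Box\psi_j$. Since $\Box\varphi_j=n-e$, for a large constant $b$ we have
$$\Box(\log e+\psi_j-b\varphi_j)\ge e-bn .$$
The maximum principle on $X_j$ gives $\log e\le C-\psi_j$.

Let $U$ be a coordinate ball around $x$ on whose closure $h$ and the $a_i$ do not vanish. The $\psi_j$ are bounded on $U$ together with their derivatives. Therefore
\begin{equation}\label{bounds}
\omega_j\ge c\,\omega_0,\qquad|\Ric\omega_j|_{\omega_j}\le C\qquad\text{on }U .
\end{equation}

{\it Step 2: local covers.} Trivialize the line bundles on $U$. The restriction of $X_j$ to $U$ is the quotient of the manifold
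$$M_j=\{(z,w)\ :\ z\in U,\ w_i^{m_i}=s_{i,t_j}(z)\}$$
by the group $\Gamma=\prod\mu_{m_i}$. Let $d_j$ be the distance on $X_j$. By \eqref{bounds} and Lemma \ref{holder}, near $x$ we have
\begin{equation}\label{dist}
c|y-y'|\le d_j(y,y')\le C|y-y'|^{\alpha/2}.
\end{equation}
Passing to a subsequence, we may assume that near $x$ the $d_j$ converge uniformly to a metric $d$, which also satisfies \eqref{dist}.

By \eqref{bounds}, there is $r>0$ such that the balls $B(y,2r)\subset M_j$ are relatively compact for all $y$ lying over points close to $x$. The projection of $B(y,r)$ contains a Euclidean ball of fixed radius by \eqref{dist}, and $\mu_j\ge c$ on $U$. So $\vol B(y,r)\ge c$. Thus (C) and (G) apply to these balls.

{\it Step 3: proof of (i).} The functions $w_i$ are bounded and holomorphic on $M_j$. By (G), their gradients are bounded over a neighborhood of $x$. Shrinking $U$, we obtain
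$$\omega_j\ge c\Big(\omega_0+\sum_idd^c|w_i|^2\Big).$$
Over a compact subset of $U\setminus Z$, the manifolds $M_j$ converge smoothly to $\{w_i^{m_i}=s_i(z)\}$, which is an orbifold chart of $U\setminus Z$. The volume forms $\mu_j\omega_0^n$ converge there to a smooth positive volume form. So the lower bound on $\omega_j$ also gives an upper bound. By the Evans--Krylov and Schauder estimates, $\varphi_j\to\varphi$ smoothly in these charts. This proves (i). It also shows that near $x$ the $\omega$-length of a path in $U\setminus Z$ is at least its $d$-length.

{\it Step 4: the dimension of $Z$.} We claim that near $x$ the Hausdorff dimension of $Z$ with respect to $d$ is at most $N-4$.

Let $y_j\in M_j$ be lifts of $x$, and let $E$ be a limit of the balls $B(y_j,r)$, as in (C). The projections converge to a $1$-Lipschitz map $\pi:E\to(U,d)$ whose image contains a neighborhood of $x$. Two points of $M_j$ whose projections are close are close up to an element of $\Gamma$. Hence the fibers of $\pi$ have at most $|\Gamma|$ points.

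On the regular part $E_{\rm reg}$ the map $\pi$ is holomorphic. Since its fibers are finite, $\pi^{-1}(Z)\cap E_{\rm reg}$ is an analytic subset of complex dimension $\le n-2$. The complement of $E_{\rm reg}$ has Hausdorff dimension $\le N-4$ by (C). So $\pi^{-1}(Z)$ has dimension $\le N-4$. As $\pi$ is Lipschitz, the claim follows.

{\it Step 5: proof of (ii).} Rescale the coordinates so that $U_1\Subset U$ is a very small ball around $x$, and let $\widetilde U_j\subset M_j$ be its preimage. By \eqref{dist}, $\widetilde U_j$ is covered by $|\Gamma|$ metric balls of very small radius. So we may assume that its connected components have diameter less than $r$.

For $z\in Z\cap\overline U_{1/4}$, take the Dirichlet Green function of $\widetilde U_j$ with pole at a lift of $z$, and sum its $\Gamma$-translates. We get a function $\Gr_{z,j}\ge0$ on $U_1$ which is harmonic outside $z$. Use (G) and the monotonicity of Green functions with respect to the domain. They give $\Gr_{z,j}\le Cd_j(z,\cdot)^{2-N}$ on $U_1$, and $\Gr_{z,j}\ge c\,d_j(z,\cdot)^{2-N}$ on a ball of fixed radius around $z$. They also bound $\Gr_{z,j}$ and its gradient on $U_{3/4}\setminus U_{1/2}$. All these bounds are uniform in $z$ and $j$.

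By Step 3, a subsequence converges to a harmonic function $\Gr_z$ on the orbifold $U_1\setminus Z$, satisfying the same bounds with $d$ in place of $d_j$. By Step 4, Lemma \ref{cover} applies to $Z\cap\overline U_{1/4}$. The resulting series $v_*=\sum b_k\Gr_{z_k}$ converges locally uniformly on $U_1\setminus Z$, so it is harmonic. It is bounded on $U_{3/4}\setminus U_{1/2}$ together with its gradient.

Let $\chi$ be a smooth cutoff function supported in $U_{3/4}$ and equal to $1$ on $U_{1/2}$. Since $\omega\ge c\,\omega_0$, both $|\nabla\chi|$ and $|\Delta\chi|$ are bounded. Thus $v=\chi v_*$ and $U^0=U_{1/4}$ have the required properties. The proposition is proved. \qed

\section{The finiteness theorems}

\subsection{Statements}

We return to the notation of Subsections \ref{defs} and \ref{cone}. The following two theorems are the main results of the paper.

\begin{theorem}\label{global}
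Let $X$ be projective of dimension $n$, and let $(X,D)$ be klt.

(i) If $-(K_X+D)$ is nef and big, then $\Hk(X,G,D)$ is a finitely generated $R$-module.

(ii) Suppose that the class of $-(K_X+D)$ contains a smooth semipositive form, for example that it is zero. Fix a finite generating set of $B$. Then there is a constant $C$ such that for all $k\ge1$, the words of length $\le k$ lie in an $R$-submodule of $\Hk(X,G,D)$ with at most $Ck^{2n}$ generators.
\end{theorem}

\begin{theorem}\label{local}
Let $x\in X$ be a fixed point of $G$ at which $(X,D)$ is klt. Then $\Hk_x(X,G,D)$ is a finitely generated $R$-module.
\end{theorem}

\subsection{Proof of Theorem \ref{global}}

In both cases the class of $-(K_X+D)$ contains a smooth $G$-invariant form $\theta\ge0$. In case (i) this follows from the basepoint-free theorem (\cite{KM}, Theorem 3.3), and $\theta$ is positive at some point because the class is big.

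Choose $\omega_0$ and all Hermitian metrics to be $G$-invariant. By the $\partial\bar\partial$-lemma, there is an invariant $F$ such that the solution of \eqref{MA} with $h=1$ has $\Ric\omega=\theta$ away from $D$. By uniqueness, $\omega$ is invariant, so it defines a metric $g$ on $O=(X\setminus Z)/G$ with $\Ric=\theta$. If $n=1$, then $Z$ is empty, and (ii) follows from the argument below with $u=1$. In case (i) we may multiply $X$ by $\mathbb P^2$, which does not change the Hecke algebra. So we assume that $n\ge2$ in case (ii) and $n\ge3$ in case (i).

Cover $X$ by finitely many of the neighborhoods $U^0$ of Proposition \ref{barrier}. Add the corresponding functions $v$ and their $G$-translates. We obtain a smooth function $v_0\ge0$ on $O$ with $\Delta v_0\le C$. Since $\omega\ge c\,\omega_0$, a path of finite length which leaves every compact subset of $O$ converges to a point of $Z/G$. Therefore $u^2g$ is complete whenever $u\ge1+\varepsilon v_0$ for some $\varepsilon>0$.

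Let $P\subset X'$ be the $G$-orbit of a small closed ball. In case (i), choose it so that $\theta>0$ on $P$. Let $\rho$ be a smooth invariant function on $X$ which equals a positive constant outside $P$ and satisfies $\int e^\rho\omega^n=\int\omega^n$. Let $\omega'=\omega_0+dd^c\varphi'$ solve \eqref{MA} with $F+\rho$ in place of $F$. The function $\varphi'-\varphi$ is bounded, and it is smooth on $O$. By the inequality of arithmetic and geometric means,
$$\tr_\omega dd^c(\varphi'-\varphi)=\tr_\omega\omega'-n\ge n(e^{\rho/n}-1).$$
So $v_1=\sup(\varphi'-\varphi)-(\varphi'-\varphi)$ is a nonnegative function with $\Delta v_1\le-c$ outside $P$.

{\it Proof of (i).} Put $u=1+av_1+\varepsilon v_0$, where $a>0$ is small and $\varepsilon>0$ is much smaller than $a$. On $P$ the Ricci curvature is positive and $\Delta u$ is small, so the left side of \eqref{curv} has a positive lower bound there. Outside $P$ we have $\Ric\ge0$ and $\Delta u\le-ac/2$. Since $N\ge6$, we have $2\sigma\ge1$, so the left side of \eqref{curv} is at least $u^{2\sigma-1}ac/2\ge ac/2$.

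Thus \eqref{curv} holds on $O$ with some $\kappa>0$. By Proposition \ref{count}, $\mathcal N_\infty(x,y)$ is finite for every $x\in O'$ and almost every $y$. Now (i) follows from Theorem \ref{span}.

{\it Proof of (ii).} Choose $b>0$ such that $v_0+bv_1$ is superharmonic outside $P$, and put $u=1+\varepsilon(v_0+bv_1)$ for $\varepsilon=1/j$. Then \eqref{curv} holds with $\kappa=-C\varepsilon$. Choose a base point $x$ for which Theorem \ref{span} holds for all $j$, and a compact set $W\subset O'$ of positive volume. There is a number $\ell$, independent of $j$, such that the generators of $B$ are represented by loops of $u^2g$-length $\le\ell$, and each point of $W$ is joined to $x$ in $O'$ by a path of $u^2g$-length $\le\ell$.

Use these paths to define $F_L(x,y)$. Then the words of length $\le k$ lie in $F_{(k+1)\ell}(x,y)$ for all $y\in W$. By Theorem \ref{span} and Proposition \ref{count}, they lie in a submodule with at most
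$$u(x)^{N-2}V_\kappa((k+1)\ell)/\vol(W)$$
generators. As $j\to\infty$, this number tends to $V_0((k+1)\ell)/\vol(W)$, which is $O(k^{2n})$. \qed

\subsection{Proof of Theorem \ref{local}}

The case $\dim X=1$ is obvious, so let $\dim X\ge2$. Replace $X$ by a smooth projective $G$-equivariant compactification of an invariant affine neighborhood of $x$, and $D$ by its closure. Choose $\omega_0$, the Hermitian metrics and $|h|$ to be $G$-invariant. Choose an invariant $F$ so that the solution of \eqref{MA} has $\Ric\omega=0$ near $x$. This is possible since $h(x)\ne0$. Average the function $v$ of Proposition \ref{barrier} over $G$.

Take coordinates in which $G$ acts by unitary matrices and $U_1$ is a sufficiently small ball around $x$. Then $\omega$ is Ricci flat and $v$ is harmonic on $O=(U_1\setminus Z)/G$. Moreover, putting $U'_\delta=(U_\delta\cap X')/G$, we have $\pi_1(U'_\delta)=\pi_1(U'_1)=B$ for all $\delta\le1$, by the local conic structure of analytic sets. The group $B$ is finitely generated.

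Since $\omega\ge c\,\omega_0$, there is $r>0$ such that paths of $\omega$-length $\le3r$ starting in $U_{1/4}$ stay in $U_{1/2}$. By Lemma \ref{holder}, any two points of $U'_\delta$ are joined in $U_1'$ by a path of length less than $\ell(\delta)$, where $\ell(\delta)\to0$ as $\delta\to0$. Fix $\delta_0<1/4$ with $\ell(\delta_0)<r$, and a compact set $W\subset U'_{\delta_0}$ of positive volume. Put
$$C_0=2^{N-2}V_0(2r)/\vol(W),$$
and choose $\delta<\delta_0$ such that $\ell:=3\ell(\delta)<r/(C_0+1)$.

For $\varepsilon=1/j$, let $u\ge1$ be an invariant function which equals $1+\varepsilon v$ on $U_{1/2}$, and which grows fast enough elsewhere to make $u^2g$ complete on $O$. Such a function exists by Proposition \ref{barrier}(ii). Choose a base point $b\in U'_\delta$ for which Theorem \ref{span} holds for all $j$.

Cut a loop in $U'_\delta$ into very short arcs and join the division points to $b$. This shows that $B$ is generated by finitely many loops at $b$ of $g$-length less than $\ell$. Now take $j$ so large that $u(b)\le2$, these loops have $u^2g$-length less than $\ell$, and every point of $W$ is joined to $b$ in $O'$ by a path of $u^2g$-length less than $r$.

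On the ball of radius $2r$ around $b$, the inequality \eqref{curv} holds with $\kappa=0$. By Proposition \ref{count}, we can find $y\in W$ with $\mathcal N_{2r}(b,y)\le C_0$ for which Theorem \ref{span} holds. By the choice of $\ell$, there is an interval $[L,L+\ell]\subset[r,2r]$ which contains the length of no admissible geodesic from $b$ to $y$. Hence
$$F_L(b,y)=F_{L+\ell}(b,y).$$
So $F_L(b,y)$ is stable under multiplication by the generators of $B$ and their inverses. It contains the class of a path, since $L\ge r$. Therefore it is the whole Hecke algebra, and it has at most $C_0$ generators. \qed

\subsection{Local systems}

\begin{corollary}\label{locsys}
In the situation of Theorem \ref{global}(i) or Theorem \ref{local}, there is a constant $C$ with the following property. Let $k$ be an algebraically closed field. For each mirror $Y$, fix a polynomial $p_Y\in k[T]$ of degree $n_Y$ with nonzero roots, depending only on the orbit of $Y$. Consider the representations of $B$ over $k$ in which $p_Y(T_Y)=0$ for all $Y$.

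(i) There are at most $C$ irreducible ones, and their dimensions are at most $\sqrt C$.

(ii) If $k=\C$ and the roots of the $p_Y$ are roots of unity, then the irreducible ones are defined over the ring of algebraic integers.

(iii) If the roots of the $p_Y$ lie in a finite subfield of $k$, then $B$ has finite image in all these representations.
\end{corollary}

\begin{proof}
Let $C$ be the number of generators of the Hecke algebra over $R$. The representations in question are modules over its specialization, which has dimension $\le C$. This gives (i). In case (ii), the irreducible modules are defined over a number field. The group $B$ acts on them through a finitely generated module over its ring of integers, so it preserves a lattice. In case (iii), $B$ acts through a finite ring.
\end{proof}

\subsection{Examples}

\begin{example}
Let $X$ be a Fano manifold, $G$ any finite group of automorphisms, and $D=0$. Then Etingof's Hecke algebra of $X,G$ is finite over $R$. This covers del Pezzo surfaces, quadrics, and the Fermat hypersurfaces of degree $d\le n+1$ in $\mathbb P^{n+1}$ with their monomial symmetry groups. In all these cases $\pi_2(X)\otimes\mathbb Q\ne0$, so the flatness theorem of \cite{Et} does not apply. Flatness may indeed fail, as it does for $X=\mathbb P^1$.
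\end{example}

\begin{example}
Let $Y\subset\mathbb P^n$ be a reduced hypersurface of degree $d$, with arbitrary singularities. Suppose that $1-1/m$ is less than the log canonical threshold of $Y$ and less than $(n+1)/d$. Then the quotient of $R[\pi_1(\mathbb P^n\setminus Y)]$ by equations of degree $m$ on the meridians is finite over $R$. For $m=2$ this applies to all plane curves of degree $\le5$ with simple singularities.
\end{example}

\begin{example}
Take any central hyperplane arrangement in $\C^n$, and attach an integer $m_Y\ge2$ to each hyperplane. The pair is klt if and only if
$$\sum_{Y\supset E}(1-1/m_Y)<\operatorname{codim}E$$
for every intersection $E$ of hyperplanes. Under this condition the Hecke algebra of the complement is finite over $R$, by Theorem \ref{local}. The arrangement need not have any symmetry.
\end{example}

\begin{example}
The discriminant of monic polynomials of degree $k\ge3$ has log canonical threshold $1/2+1/k$, and the local fundamental group of its complement is Artin's braid group on $k$ strands. Theorem \ref{local} gives finiteness of the Hecke algebra of degree $m$ when $1/m+1/k>1/2$. By Coxeter's theorem \cite{Cox}, these are exactly the cases in which the quotient of the braid group by the $m$-th powers of the generators is finite. So the klt condition cannot be weakened here.
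\end{example}

\begin{example}
Let $W\subset U(n)$ be a complex reflection group, $n\ge2$. Theorem \ref{myers} for $M=S^{2n-1}$ says that its Hecke algebra is spanned by $|W|$ elements. This recovers the known spanning statement behind the Brou\'e--Malle--Rouquier conjecture, and shows that the bound in Theorem \ref{myers} is attained.
\end{example}

\begin{example}
If $X$ is an abelian variety and $D=0$, then the group algebra of the orbifold fundamental group is a specialization of $\Hk(X,G,0)$, and it has growth of degree $2n$. So the exponent in Theorem \ref{global}(ii) is optimal.
\end{example}

\section{Related results and open questions}

\subsection{Finiteness of Hecke algebras}

The algebraic form of the PBW problem for Hecke algebras of varieties is posed in \cite{Et}, Subsection 4.6. For complex reflection groups, finite generation and freeness were proved through the classification by many authors; see \cite{CC} for the list of contributions. The case $X=\mathbb P^1$ is due to Etingof and Rains \cite{ER1,ER2}. We do not know of an earlier finiteness theorem for Hecke algebras of general Fano manifolds or of general klt hypersurface singularities. A different link between orbifold Hecke algebras and geometry, through holomorphic curves, is developed by Honda, Krutowski, Tian and Yuan \cite{HKTY}.

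\subsection{Finiteness of fundamental groups}

At $q_{jY}=e^{2\pi\sqrt{-1}j/n_Y}$ the Hecke algebra becomes the group algebra of an orbifold fundamental group. Theorem \ref{myers} then reduces to the theorems of Myers and Bishop, and Theorem \ref{global}(ii) is the analog of Milnor's growth estimate \cite{Mi}. Theorems \ref{global}(i) and \ref{local} reduce to results of Kobayashi \cite{Ko} and Braun \cite{Br}. Their arguments take place on covering spaces, which are not available for other values of the parameters. Theorem \ref{span} serves as a replacement.

\subsection{Sources of the method}

The proof of Theorem \ref{span} adapts the classical direct method for constructing minimal geodesics. The curvature condition \eqref{curv} and the change of parameter in Proposition \ref{count} come from Wylie and Yeroshkin \cite{WY} and from Antonelli and Xu \cite{AX}. Sending a singular set to infinity by means of Green functions is a familiar device in the study of scalar curvature; see for instance \cite{LM}. The use of $\psi_j$ in the Chern--Lu estimate follows an idea of P\u aun \cite{Pa}.

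\subsection{Open questions}

Braun's theorems hold for klt pairs on singular varieties. We expect Theorems \ref{global} and \ref{local} to hold in the same generality, but we have not proved this. Section 2 applies without change. What is missing is Proposition \ref{barrier}, whose proof uses a local smoothing.

It would also be interesting to find the best bound for the number of generators of $\Hk_x(X,G,D)$. The proof of Theorem \ref{local} suggests that it is governed by the volume density at $x$ of the metric on $X/G$. For a reflection group this density is $1/|G|$.

\end{document}
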